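\documentclass[12pt,reqno]{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\def\ZZ{{\mathbb Z}}
\def\NN{{\mathbb N}}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\cA{{\cal A}}
\def\cC{{\cal C}}
\def\cD{{\cal D}}
\def\cL{{\cal L}}
\def\cT{{\cal T}}
\def\low{{\rm low}}
\def\high{{\rm high}}

\newtheorem{theo}{Theorem}
\newtheorem{corol}{Corollary}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}[lemm]{Proposition}
\newtheorem{defi}[lemm]{Definition}
\numberwithin{equation}{section}

\newenvironment{demo}[1][Proof]{\smallskip\noindent{\bf #1: }}{\hfill$\Box$\medskip}

\title{A Minimal Lamination with Hyperbolic Leaves in the Complex Projective Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct a compact subset of the complex projective plane which is laminated by holomorphic curves and has no compact leaf. This answers a question of Ghys and of Forn{\ae}ss and Sibony. The lamination is minimal and transversely Lipschitz, and it has no transverse invariant measure. Its leaves are infinite trees of pairs of pants lying close to four lines. The intersections which B\'ezout's theorem would impose on closed curves are pushed to infinity along these trees. We deduce that every smooth projective surface contains a minimal lamination without transverse invariant measure. The geodesic flow along its hyperbolic leaves has a single u-Gibbs state, which describes almost every geodesic of every leaf. Our example in the plane is not tangent to a holomorphic foliation, and the exceptional minimal set problem for such foliations is not settled here.
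\end{abstract}

\section{Introduction}

\subsection{Laminations versus foliations in the projective plane}

The ergodic theory of foliations by hyperbolic surfaces is best understood on compact spaces without singularities. There, harmonic measures correspond to the u-Gibbs states of the geodesic flow along the leaves, and these states describe almost every geodesic. Bonatti, G\'omez-Mont and Mart\'{\i}nez \cite{BGM} developed this theory with holomorphic foliations of complex surfaces in mind. On the projective plane $\PP^2$, however, every holomorphic foliation is singular. Apart from algebraic curves, it has not been known whether $\PP^2$ contains any object to which the theory applies.

This question has two forms. Camacho, Lins Neto and Sad \cite{CLS} asked whether a leaf of a holomorphic foliation of $\PP^2$ can stay away from the singular points. This is the \emph{exceptional minimal set problem}. Ghys \cite{Ghys} and Forn{\ae}ss and Sibony \cite{FS05,FS08} raised the underlying question, in which no ambient foliation is given:

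\begin{quote}
\emph{Does $\PP^2$ contain a compact lamination by Riemann surfaces other than a smooth algebraic curve?}
\end{quote}

Much has been proved about these hypothetical objects. A lamination of $\PP^2$ without compact leaves has no transverse invariant measure \cite{HM,FS05}. If it is transversely Lipschitz, it carries a unique harmonic current \cite{FS08,DNS}. An exceptional minimal set contains a leaf with hyperbolic holonomy \cite{BLM}. On the constructive side, Ghys and Deroin produced many maps from laminations to projective spaces that are holomorphic along the leaves \cite{Ghys,Deroin}, and Forn{\ae}ss, Sibony and Wold embedded minimal laminations in $\PP^3$ \cite{FSW}. In a surface, a crossing of two curves survives perturbation, so general position cannot make the leaves disjoint.

\subsection{A lamination without compact leaves}

In Sections 2 to 5 we answer the second question.

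\begin{theo}\label{t.main}
The complex projective plane contains a compact lamination by Riemann surfaces which has no compact leaf. More precisely, for every $\varepsilon>0$ there is a lamination $\cL\subset\PP^2$ such that:

1) Every leaf is dense in $\cL$, and there is no transverse invariant measure.

2) $\cL$ is Lipschitz, its transversals are Cantor sets, and its Hausdorff dimension is less than $2+\varepsilon$.

3) All but countably many leaves are homeomorphic to a sphere minus a Cantor set.
\end{theo}

We start from four lines: $y=0$, $x=0$, $x=1$ and the line at infinity. The last three are concurrent. A leaf is made of \emph{sheets}, each close to one of the lines, joined by thin \emph{necks} near the crossing points. A sheet near $y=0$ is followed by two sheets, near $x=0$ and $x=1$. Each of these is followed by a sheet near the line at infinity, and then by a new sheet near $y=0$.

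At the triple point two branches merge without crossing. The model is the pair of conics $XY=\eta$ and $X(Y-X)=\eta$. They follow different lines at one end and the same line $X=0$ at the other, and they have no common point in the $(X,Y)$-plane. Their four intersections have been pushed to the far end of that line.

We keep pushing these intersections forward. The difference of two nearby sheets will be close to a polynomial whose zeros are all hidden inside necks. A zero of order $f$ hidden in a neck comes back on the next sheet as a polynomial of degree $f+3$, so one turn around the configuration adds $9$ to the degree. But on the line $y=0$ the zeros can be shared between two necks. The degrees therefore never exceed $18$, and the process can go on forever. The work consists in doing this for all pairs of sheets at once, with necks of a fixed size.

The resulting lamination has the combinatorics of the minimal set of Hirsch's foliation \cite{Hirsch}. Sending an obstruction to infinity along a tree is a familiar use of non-amenability; see \cite{BW}. Opening infinitely many nodes by a fixed point argument in a space of bounded sequences is a method of Traizet \cite{Traizet}. What is new here is the merging configuration and the control of all the differences.

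\subsection{Laminations by hyperbolic leaves in projective surfaces}

Because its transverse dimension is small, $\cL$ can be moved so as to be transverse to any given algebraic curve. It can then be lifted through branched coverings. In Section 6 we obtain:

\begin{theo}\label{t.surfaces}
Every smooth complex projective surface contains a minimal Lipschitz lamination by Riemann surfaces with no transverse invariant measure, and in particular with no compact leaf.
\end{theo}

The theorems of \cite{BGM} and \cite{DNS} for nonsingular laminations thus have examples in every projective surface. Combining them gives:

\begin{corol}\label{c.flow}
The laminations of Theorems \ref{t.main} and \ref{t.surfaces} have hyperbolic leaves and a unique harmonic measure. Their laminated geodesic flow has a unique u-Gibbs state $\mu$. In every leaf, the positive orbit of Lebesgue almost every unit vector is equidistributed with respect to $\mu$.
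\end{corol}

We do not solve the problem of Camacho, Lins Neto and Sad. A parity argument (Proposition \ref{p.nofoliation}) shows that $\cL$ is not tangent to any holomorphic foliation of $\PP^2$. Theorem \ref{t.main} does show that a proof that exceptional minimal sets do not exist must use more than their structure of Lipschitz lamination.

Section 2 describes the two kinds of pieces, Section 3 glues them, and Section 4 proves that they are disjoint. Theorem \ref{t.main} is proved in Section 5. Up to that point we use only elementary complex analysis and the contraction principle.

\section{Necks and sheets}

\subsection{Basic definitions}

\begin{defi}
A \emph{lamination} in a complex surface is a non-empty compact subset which, near each of its points and in suitable holomorphic coordinates, is a union of pairwise disjoint holomorphic graphs $y=F_\alpha(x)$ over a disc, depending continuously on a parameter $\alpha$. It is \emph{Lipschitz} if these charts can be chosen so that
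$$|F_\alpha(x)-F_{\alpha'}(x)|\leq C\,|F_\alpha(x')-F_{\alpha'}(x')|$$
for all $x,x',\alpha,\alpha'$. It is \emph{minimal} if all its leaves are dense in it.
\end{defi}

The Lipschitz condition does not depend on the coordinates, up to shrinking the charts. It is the condition called bi-Lipschitz in \cite{DNS}.

Let $\cA$ be the Banach algebra of Laurent series $b=\sum b_k\zeta^k$ on the unit circle, with norm $\sum|b_k|$. We write $b_+$ for the part of $b$ with $k>0$, $b_0$ for the constant term, and $b_{\geq0}=b_0+b_+$. Let $H=\ell^1(\ZZ)$, with its standard basis $(e_k)$. We put $k^\pm=\max(\pm k,0)$.

We fix $\rho=1/4$. The construction depends on one small parameter $\delta>0$. The symbol $O(\cdot)$ refers to the norm of the space at hand, and its constant is absolute. We will require finitely many times that $\delta$ be small enough.

\subsection{Four lines and three charts}

Let $(x,y)$ be affine coordinates on $\PP^2$. We use the three charts
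$$(x_1,y_1)=\Big(\frac1y,\frac xy\Big),\qquad (x_2,y_2)=\Big(\frac yx,\frac1x\Big),\qquad (x_3,y_3)=(x,y).$$
With indices taken modulo $3$, they satisfy $(x_{j+1},y_{j+1})=(1/y_j,\,x_j/y_j)$. Our four lines are $y_1=0$, $y_1=x_1$, $y_2=0$ and $y_3=0$.

Charts $1$ and $2$ have one \emph{hole}, $c=0$. Chart $3$ has two holes, $c=0$ and $c=1$. Put
$$D_j=\{x\in\CC:\ |x|\leq 1/\delta,\ \ |x-c|\geq\delta^2\text{ for each hole $c$ of chart }j\}.$$
To each hole corresponds a \emph{box} $B_{j,c}=\{|z|\leq1,\,|w|\leq 1\}$, where $z=(x_j-c)/\delta^2$ and $w=y_j/\delta$. In this box the next chart is given by
\begin{equation}\label{e.transition}
x_{j+1}=\frac1{\delta w},\qquad y_{j+1}=c\,x_{j+1}+\delta\,\frac zw .
\end{equation}
We also define the \emph{tubes}
$$R_{1,c}=\{x_1\in D_1,\ |y_1-cx_1|<\delta/2\},\qquad R_j=\{x_j\in D_j,\ |y_j|<\delta/2\},$$
for $c=0,1$ and $j=2,3$.

\begin{lemm}\label{l.regions}
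The four boxes are pairwise disjoint, and so are the three sets $R_{1,0}\cup R_{1,1}$, $R_2$ and $R_3$. A tube meets a box only over a boundary circle of $D_j$. Over the circle around the hole $c$ it meets only $B_{j,c}$. Over the outer circle, $R_{1,c}$, $R_2$ and $R_3$ meet only $B_{3,c}$, $B_{1,0}$ and $B_{2,0}$ respectively.
\end{lemm}

\begin{demo}
In the coordinates $(x,y)$, with the obvious reading on the line at infinity, these sets are
$$\begin{array}{ll}
B_{3,c}:\ |x-c|\leq\delta^2,\ |y|\leq\delta; & R_{1,c}:\ \delta\leq|y|\leq\delta^{-2},\ |x-c|<\delta|y|/2;\\[2pt]
B_{1,0}:\ |y|\geq\delta^{-2},\ |x/y|\leq\delta;\quad & R_2:\ \delta^2\leq|y/x|\leq1/\delta,\ |x|>2/\delta;\\[2pt]
B_{2,0}:\ |x|\geq1/\delta,\ |y/x|\leq\delta^2; & R_3:\ x\in D_3,\ |y|<\delta/2.
\end{array}$$
On $R_2\cup B_{2,0}$ we have $|x|\geq 1/\delta$ and $\delta|y|\leq|x|$. This is incompatible with the inequality $|x|<1+\delta|y|/2$, which holds on $R_{1,c}$. The other assertions can be read directly from the list.
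\end{demo}

\subsection{Necks}

For $g\in H$ with $\|g\|<1/16$, put
$$G_g(z,w)=\sum_{k\geq0}g_kz^k+\sum_{k<0}g_kw^{-k},$$
and define the \emph{neck}
$$N_g=\{|z|\leq1,\ |w|\leq 1:\ zw=\rho+G_g(z,w)\}.$$
On $N_g$ we have $3/16<|zw|<5/16$, so $|z|>2/5$ or $|w|>2/5$. By Rouch\'e's theorem, the part of $N_g$ where $|z|>2/5$ is a graph over $\{2/5<|z|\leq1\}$, holomorphic in the interior and continuous up to the boundary. The same holds with $z$ and $w$ exchanged. These graphs depend continuously on $g$. So $N_g$ is a smooth curve, and it is an annulus because $N_0$ is one.

We write its boundary circles as $w=\varphi_g(z)$ for $|z|=1$, and $z=\psi_g(w)$ for $|w|=1$. Thus $\varphi_0=\rho/z$ and $\psi_0=\rho/w$.

\begin{lemm}\label{l.neck}
The maps $g\mapsto\varphi_g$ and $g\mapsto\psi_g$ are holomorphic with values in $\cA$, and their norms are less than $5/16$. Their derivatives at $g=0$ are
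\begin{equation}\label{e.derivative}
D\varphi(e_k)=\rho^{k^-}z^{k-1},\qquad D\psi(e_k)=\rho^{k^+}w^{-k-1}.
\end{equation}
For $\|g\|,\|g'\|\leq1/32$ we have
\begin{equation}\label{e.secant}
\varphi_{g}-\varphi_{g'}=D\varphi(g-g')+O\big((\|g\|+\|g'\|)\,\|g-g'\|\big),
\end{equation}
and similarly for $\psi$.
\end{lemm}

\begin{demo}
The map $\varphi\mapsto z^{-1}(\rho+G_g(z,\varphi))$ sends the ball of radius $1/2$ of $\cA$ into the ball of radius $5/16$. It is $\|g\|$-Lipschitz, because $k2^{1-k}\leq1$ for $k\geq1$. Its fixed point is $\varphi_g$, and it depends holomorphically on $g$. Differentiating at $g=0$ gives $D\varphi(g)=z^{-1}G_g(z,\rho/z)$, which is \eqref{e.derivative}. Cauchy's estimates give \eqref{e.secant}. The case of $\psi$ is symmetric.
\end{demo}

\begin{lemm}\label{l.winding}
Suppose that $\varphi_g-\varphi_{g'}$ and $\psi_g-\psi_{g'}$ do not vanish on the unit circle, and that their winding numbers are $f$ and $-f-2$. Then $N_g\cap N_{g'}=\emptyset$.
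\end{lemm}

\begin{demo}
Let $\Theta$ be the restriction of $zw-\rho-G_{g'}$ to $N_g$. On the boundary circle $|z|=1$,
\begin{equation}\label{e.Theta}
\Theta=(\varphi_g-\varphi_{g'})\,(z-\theta),
\end{equation}
where $\theta$ is a divided difference of $G_{g'}$ in the variable $w$. Since $|\theta|\leq\|g'\|<1$, the winding number of $\Theta$ on this circle is $f+1$. In the same way it is $-f-1$ on the circle $|w|=1$. Both circles carry their orientation as the boundary of $N_g$. By the argument principle $\Theta$ has no zero.
\end{demo}

\subsection{Sheets}

We parametrize the outer circle of $D_j$ by $x=1/(\delta w)$, $|w|=1$, and the circle around the hole $c$ by $x=c+\delta^2z$, $|z|=1$. A \emph{datum} on $D_j$ is a family $b=(b_\infty;(b_c)_c)$ of elements of $\cA$, one for each boundary circle. It \emph{extends} if it is the boundary value of a function continuous on $D_j$ and holomorphic in the interior.

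The Cauchy integral of $b$ is
$$\cC b(x)=\sum_{k\leq0}(b_\infty)_k(\delta x)^{-k}+\sum_c\sum_{k<0}(b_c)_k\Big(\frac{x-c}{\delta^2}\Big)^k .$$
So $b$ extends if and only if its \emph{defect} $\cD b=b-\cC b|_{\partial D_j}$ vanishes.

\begin{lemm}\label{l.defect}
The component $(\cD b)_\infty$ contains only positive powers of $w$, and $(\cD b)_c$ contains only non-negative powers of $z$. Moreover
$$(\cD b)_\infty=(b_\infty)_++O(\delta\|b\|),\qquad (\cD b)_c=(b_c)_{\geq0}-(b_\infty)_0+O(\delta\|b\|).$$
The datum $b^0=(\rho w^{-2};(\rho z^{-1})_c)$ satisfies $\cD b^0=O(\delta^2)$.
\end{lemm}

\begin{demo}
On the outer circle, $\delta^2/(x-c)=\delta^3w/(1-c\delta w)$ contains only positive powers of $w$ and has norm $O(\delta^3)$. On the circle around $c$, both $\delta x$ and $\delta^2/(x-c')$, for a hole $c'\neq c$, contain only non-negative powers of $z$. Their norms are $O(\delta)$ and $O(\delta^2)$. All the assertions follow by substitution in $\cC b$.
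\end{demo}

\section{Gluing along a Cantor set}

\subsection{The gluing problem}

Let $K$ be the Cantor set of sequences $\alpha=\alpha_1\alpha_2\ldots$ of zeros and ones. A point of $K$ records the holes through which a sheet has been reached, starting with the most recent. We write $\ell(u)$ for the length of a finite word $u$. When a finite word is used as a point of $K$, it is completed by zeros.

Suppose that $g_1,g_2,g_3:K\to H$ are continuous and of norm less than $1/16$. Let $N_j(\alpha)$ be the neck with parameter $g_j(\alpha)$, placed in $B_{3,\alpha_1}$ if $j=1$ and in $B_{j-1,0}$ if $j=2,3$. Consider the following data on $D_1$, $D_2$ and $D_3$:
\begin{align*}
b_1(\alpha)&=\big(\psi_{g_1(\alpha)}/w\,;\ \varphi_{g_2(\alpha)}-\alpha_1\delta z\big),\\
b_2(\alpha)&=\big(\psi_{g_2(\alpha)}/w\,;\ \varphi_{g_3(\alpha)}\big),\\
b_3(\alpha)&=\big(\psi_{g_3(\alpha)}/w\,;\ \varphi_{g_1(0\alpha)},\ \varphi_{g_1(1\alpha)}\big).
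\end{align*}
If they extend to functions $F_{j,\alpha}$, we define the \emph{sheets} as the following graphs over $D_j$:
$$S_1(\alpha):\ y_1=\alpha_1x_1+\delta F_{1,\alpha}(x_1),\qquad S_j(\alpha):\ y_j=\delta F_{j,\alpha}(x_j)\quad(j=2,3).$$
By the maximum principle $|F_{j,\alpha}|<1/2$, so these sheets lie in $R_{1,\alpha_1}$, $R_2$ and $R_3$.

By \eqref{e.transition}, two consecutive terms of the chain
\begin{equation}\label{e.chain}
N_1(\alpha),\ S_1(\alpha),\ N_2(\alpha),\ S_2(\alpha),\ N_3(\alpha),\ S_3(\alpha)
\end{equation}
share a boundary circle. The circle of $S_3(\alpha)$ around the hole $c$ is shared with $N_1(c\alpha)$. Near a shared circle, the neck and the sheet are graphs over the two sides of a circle in the same coordinate, $z$ or $w$. By Morera's theorem they form a single holomorphic graph.

We have to choose the $g_j$ so that all the data extend and different sheets do not meet.

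\subsection{The tree of differences}

Let $\cT$ be the tree whose vertices are the pairs $v=(j,u)$, where $j\in\{1,2,3\}$ and $u$ is a finite word. The only child of $(1,u)$ is $(2,u)$, and the only child of $(2,u)$ is $(3,u)$. The children of $(3,u)$ are $(1,0u)$ and $(1,1u)$. The root is $o=(1,\emptyset)$, its child is $o'=(2,\emptyset)$, and the depth of $v$ is $|v|=3\ell(u)+j-1$. Each child $v'$ corresponds to a hole $c(v')$, which is $1$ if $v'=(1,1u)$ and $0$ otherwise.

The vertex $(j,u)$ will describe the difference between the pieces of index $j$ for two sequences which begin with $u1$ and $u0$.

We define integers $n(v)$, and $f(v)$ for $v\neq o$, starting from $n(o)=1$. If $v'$ is the only child of $v$, put $f(v')=n(v)$. At a branching, put
$$f(1,0u)=\lceil n(3,u)/2\rceil,\qquad f(1,1u)=\lfloor n(3,u)/2\rfloor .$$
In all cases put $n(v')=f(v')+3$. By induction,
$$1\leq n(1,u)\leq12,\qquad 4\leq n(2,u)\leq15,\qquad 7\leq n(3,u)\leq18,$$
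and so $1\leq f(v)\leq15$. The monic polynomial
$$\Pi_v(x)=\prod_{v'\text{ child of }v}(x-c(v'))^{f(v')}$$
has degree $n(v)$ and does not vanish on $D_j$.

Finally we define the expected sizes of the differences. Put $A_o=1/\delta$ and $m_o=\delta$. For a child $v'$ of $v$, with $f=f(v')$, put
\begin{equation}\label{e.sizes}
m_{v'}=\pm A_v\,\delta^{2f},\qquad A_{v'}=m_{v'}\,\rho^{f+1}\delta^{f+3},
\end{equation}
where the sign is the value of $\Pi_v(x)/(x-c(v'))^f$ at $c(v')$. Note that $m_{o'}=\delta$. These choices give
\begin{equation}\label{e.model}
\begin{aligned}
A_v\Pi_v&=m_{v'}\,z^{f(v')}\,(1+O(\delta))&&\text{on the circle around }c(v'),\\
A_v\Pi_v&=m_v\,\rho^{f(v)+1}w^{-f(v)-3}\,(1+O(\delta))&&\text{on the outer circle, if }v\neq o.
\end{aligned}
\end{equation}

\begin{lemm}\label{l.sizes}
If $v=(j,u)\neq o$, then $|m_v|\leq\delta^{6|v|-5}$. For every word $t$,
$$|m_{(j,ut)}|\leq\delta^{18\ell(t)}\,|m_{(j,u)}|.$$
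\end{lemm}

\begin{demo}
Since $f\geq1$, we have $|A_{v'}|\leq\delta^6|A_v|$ and $|m_{v'}|\leq\delta^2|A_v|$. This gives the first bound.

The map $(j,u)\mapsto(j,ut)$ identifies $\cT$ with the subtree rooted at $(1,t)$. We have $n(1,t)\geq n(o)$, and the rules defining $n$ and $f$ are monotone. Hence $f(j,ut)\geq f(j,u)$ for all $(j,u)\neq o$. Each factor in \eqref{e.sizes} is therefore at most as large in the subtree as at the corresponding place of $\cT$. Since $|A_{(1,t)}|\leq\delta^{18\ell(t)}|A_o|$, the second bound follows.
\end{demo}

\subsection{The linearized equation}

Let $v\neq o$ and $f=f(v)$. We split a vector $s\in H$ attached to $v$ as
$$s=s^{\low}+a\,e_{f+1}+s^{\high},$$
where $s^\low$ and $s^\high$ involve the indices $k\leq f$ and $k\geq f+2$. Put
$$\Phi_vs=\sum_k\rho^{k^-}s_k\,z^{k-f-1},\qquad \Psi_vs=\sum_k\rho^{k^+-f-1}s_k\,w^{f+1-k}.$$
These operators are uniformly bounded, because $f\leq15$. Both send $e_{f+1}$ to $1$, and
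\begin{equation}\label{e.projections}
(\Phi_vs)_{\geq0}=a+\Phi_vs^\high,\qquad(\Psi_vs)_0=a,\qquad(\Psi_vs)_+=\Psi_vs^\low .
\end{equation}
The maps $s^\high\mapsto\Phi_vs^\high$ and $s^\low\mapsto\Psi_vs^\low$ are isomorphisms onto the space of series with only positive powers. Their inverses have norm at most $1$.

If $g,g'=O(\delta)$ and $g-g'=m_vs$, then Lemma \ref{l.neck} gives
\begin{equation}\label{e.normalized}
\frac{\varphi_g-\varphi_{g'}}{m_vz^f}=\Phi_vs+O(\delta\|s\|),\qquad
\frac{w^{f+2}(\psi_g-\psi_{g'})}{m_v\rho^{f+1}}=\Psi_vs+O(\delta\|s\|).
\end{equation}
The error terms are relative to $\|s\|$, however small $m_v$ is. This is what makes all our estimates uniform over the tree.

\begin{lemm}\label{l.linear}
Let $v=(j,u)\neq o$, and let $\alpha,\alpha'$ be two sequences which begin with $u$. Suppose that all the neck parameters are $O(\delta)$. Suppose also that the parameters occurring in $b_j(\alpha)$ and $b_j(\alpha')$ differ by $m_vs_v$ on the outer circle, and by $m_{v'}s_{v'}$ on the circle around $c(v')$ for each child $v'$. Then the defect of $(b_j(\alpha)-b_j(\alpha'))/(A_v\Pi_v)$ is
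$$\Big(\Psi_vs_v^\low\,;\ \big(a_{v'}-a_v+\Phi_{v'}s_{v'}^\high\big)_{v'}\Big)+O\Big(\delta\|s_v\|+\delta\sum_{v'}\|s_{v'}\|\Big).$$
\end{lemm}

\begin{demo}
If $j=1$ then $u\neq\emptyset$, so the terms $\alpha_1\delta z$ cancel. By \eqref{e.model} and \eqref{e.normalized}, the datum equals $(\Psi_vs_v;(\Phi_{v'}s_{v'})_{v'})$ up to the stated error. Apply Lemma \ref{l.defect} and \eqref{e.projections}.
\end{demo}

\subsection{Existence of the sheets}

Our unknown is a family $\xi=(\gamma_1,\gamma_2,\gamma_3,(s_v)_{v\in\cT})$ of elements of $H$ subject to
\begin{equation}\label{e.constraints}
(\gamma_j)_0=(\gamma_j)_{-1}=(\gamma_j)_{-2}=0,\qquad (s_o)_0=(s_o)_{-1}=0 .
\end{equation}
These families form a Banach space for the norm
$$\|\xi\|=\max\Big(\max_j\|\gamma_j\|,\ \sup_v2^{-|v|}\|s_v\|\Big).$$
To $\xi$ we associate the neck parameters
\begin{equation}\label{e.ansatz}
g_j(\alpha)=\delta\gamma_j+\sum_{k:\,\alpha_k=1}m_{(j,\alpha_1\ldots\alpha_{k-1})}\ s_{(j,\alpha_1\ldots\alpha_{k-1})}.
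\end{equation}
If $\|\xi\|<2$, Lemma \ref{l.sizes} shows that the series converges uniformly, so that $g_j$ is continuous, and that $g_j=O(\delta)$. For every finite word $u$,
\begin{equation}\label{e.increment}
g_j(u1)-g_j(u0)=m_{(j,u)}\,s_{(j,u)}.
\end{equation}

\begin{prop}\label{p.existence}
For small $\delta$ there is $\xi$, with $\|\xi\|\leq1$, such that $b_j(\alpha)$ extends for all $j$ and all $\alpha\in K$.
\end{prop}

\begin{demo}
Here $0$ and $1$ denote the sequences $000\ldots$ and $100\ldots$. We solve the equations
$$\begin{array}{lll}
{\rm(E1)}& \delta^{-1}\,\cD\, b_j(0)=0 &\text{for }j=1,2,3,\\[3pt]
{\rm(E2)}& \delta^{-1}\,\cD\big(b_1(1)-b_1(0)\big)=0,\\[3pt]
{\rm(E3)}& \cD\Big(\dfrac{b_j(u1)-b_j(u0)}{A_v\Pi_v}\Big)=0\quad&\text{for }v=(j,u)\neq o.
\end{array}$$
This is enough. Indeed, the equations say that $b_j(0)$ and all the differences $b_j(u1)-b_j(u0)$ extend. By induction on $\ell(u)$, the datum $b_j(u)$ extends for every finite word. By continuity, $b_j(\alpha)$ extends for every $\alpha$.

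Let $E(\xi)$ be the collection of the left-hand sides. It lies in the Banach space of families of series of the shape given by Lemma \ref{l.defect}, with the supremum norm and the weight $2^{-|v|}$ in (E3).

\medskip
\noindent\emph{Leading terms.} For $g\in H$ put $g^>=\sum_{k\geq1}g_kz^{k-1}$ and $g^<=\sum_{k\leq-3}g_kw^{-k-2}$. By \eqref{e.derivative},
$$(D\varphi(g))_{\geq0}=g^>,\qquad (D\psi(g)/w)_+=g^<,\qquad (D\psi(g)/w)_0=g_{-2}.$$
We have $g_j(0)=\delta\gamma_j$, $g_1(1)=\delta(\gamma_1+s_o)$ and $g_2(1)=\delta(\gamma_2+s_{o'})$. Apply Lemmas \ref{l.neck} and \ref{l.defect} to (E1) and (E2), and Lemma \ref{l.linear} with \eqref{e.increment} to (E3). For $\|\xi\|<2$, up to an error $O(\delta)$ in the weighted norm, the left-hand sides are
$$\begin{array}{ll}
{\rm(E1)}&(\gamma_1^<;\ \gamma_2^>),\qquad(\gamma_2^<;\ \gamma_3^>),\qquad\big(\gamma_3^<;\ \gamma_1^>,\ (\gamma_1+s_o)^>\big),\\[4pt]
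{\rm(E2)}&\big(s_o^<\,;\ s_{o'}^>-(s_o)_{-2}-z\big),\\[4pt]
{\rm(E3)}&\big(\Psi_vs_v^\low\,;\ (a_{v'}-a_v+\Phi_{v'}s_{v'}^\high)_{v'}\big).
\end{array}$$
Thus $E(\xi)=\Lambda\xi-\xi_*+r(\xi)$. Here $\Lambda$ is a bounded linear operator which does not depend on $\delta$, the vector $\xi_*$ consists of the single term $z$ in (E2), and $r(\xi)=O(\delta)$.

\medskip
\noindent\emph{The operator $\Lambda$ is an isomorphism.} We solve $\Lambda\xi=\eta$ in the following order.
\begin{itemize}
\item[$\cdot$] By \eqref{e.constraints}, (E1) determines $\gamma_1,\gamma_2,\gamma_3$ and $s_o^>$.
\item[$\cdot$] The outer components of (E2) and (E3) determine $s_o^<$, and $s_v^\low$ for all $v\neq o$. Since $f(o')=1$, this includes $(s_{o'})_1$.
\item[$\cdot$] In the hole component of (E2), the constant term is $(s_{o'})_1-(s_o)_{-2}$. It determines $(s_o)_{-2}$. The other terms determine $a_{o'}=(s_{o'})_2$ and $s_{o'}^\high$.
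\item[$\cdot$] The hole components of (E3) determine $s_{v'}^\high$ and $a_{v'}-a_v$ for all the remaining vertices $v'$.
\end{itemize}
Each component of $\eta$ is used exactly once, and each step is a bounded operation. Summing the increments $a_{v'}-a_v$ along the path from $o'$ is bounded too, because $\sum_{i\leq d}2^i<2^{d+1}$. So $\Lambda^{-1}$ exists and is bounded.

\medskip
\noindent\emph{The fixed point.} The vector $\xi_0=\Lambda^{-1}\xi_*$ is given by $\gamma_j=0$, $s_o=0$ and $s_v=e_{f(v)+1}$ for $v\neq o$. Its norm is $1/2$. Each weighted component of $r$ is holomorphic and $O(\delta)$ on the ball $\|\xi\|<2$. By Cauchy's estimates, $r$ is $O(\delta)$-Lipschitz on the closed unit ball. Hence $\xi\mapsto\xi_0-\Lambda^{-1}r(\xi)$ is a contraction of this ball into itself. Its fixed point satisfies $E(\xi)=0$.
\end{demo}

From now on $\xi$ is this solution.

\section{Disjointness of the sheets}

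The equations above only involve special pairs of sequences. We now show that an arbitrary pair of distinct sequences behaves as the model predicts.

\begin{prop}\label{p.disjoint}
Let $\beta,\beta'\in K$ with $\beta_1=1$ and $\beta_1'=0$. There are numbers $a_v\neq0$, $v\in\cT$, with the following properties. Let $v=(j,u)$, $\alpha=u\beta$ and $\alpha'=u\beta'$.

1) The difference of the functions of $x_j$ whose graphs are $S_j(\alpha)$ and $S_j(\alpha')$ is $\delta A_va_v\Pi_v\,(1+O(\delta))$, uniformly on $D_j$.

2) If $v\neq o$ and $f=f(v)$, then
\begin{align*}
\varphi_{g_j(\alpha)}-\varphi_{g_j(\alpha')}&=m_va_v\,z^f\,(1+O(\delta)),\\
\psi_{g_j(\alpha)}-\psi_{g_j(\alpha')}&=m_va_v\,\rho^{f+1}w^{-f-2}\,(1+O(\delta)).
\end{align*}
\end{prop}

\begin{demo}
For $v=(j,u)\neq o$ put
$$\sigma_v=\frac{g_j(u\beta)-g_j(u\beta')}{m_v}=\sigma_v^\low+a_ve_{f(v)+1}+\sigma_v^\high .$$
This defines $a_v$. Put $\nu_v=\|\sigma_v\|$, and $a_o=\nu_o=1$. The proof is an invariant cone argument: we show that $a_v$ dominates the rest of $\sigma_v$.

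\medskip
\noindent\emph{A growth bound.} In \eqref{e.ansatz}, the terms with $k\leq\ell(u)$ are the same for $u\beta$ and $u\beta'$. So $m_v\sigma_v$ is $m_vs_v$ plus a sum of terms $\pm m_{(j,ut)}s_{(j,ut)}$, where $t$ is a non-empty word and at most two words of each length occur. By Lemma \ref{l.sizes},
\begin{equation}\label{e.growth}
\nu_v\leq2^{|v|}\Big(1+2\sum_{i\geq1}8^i\delta^{18i}\Big)\leq2^{|v|+1}.
\end{equation}

\noindent\emph{Local inequalities.} Let $h_v$ be the difference considered in 1), divided by $\delta A_v\Pi_v$. It is holomorphic, so its boundary values have zero defect. For $v\neq o$ we apply Lemma \ref{l.linear}. At the root,
$$h_o=1+\frac{\delta\,(F_{1,\beta}-F_{1,\beta'})}{x_1}.$$
This equals $1+O(\delta^2)$ on the outer circle. On the inner circle it equals
$$\frac{\varphi_{g_2(\beta)}-\varphi_{g_2(\beta')}}{\delta z}=\Phi_{o'}\sigma_{o'}+O(\delta\nu_{o'}),$$
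and we apply Lemma \ref{l.defect}. In both cases we find that, for each child $v'$ of $v$, the quantities
\begin{equation}\label{e.local}
\|\sigma_v^\low\|\ \ (\text{if }v\neq o),\qquad\|\sigma_{v'}^\high\|,\qquad|a_{v'}-a_v|
\end{equation}
are at most $C\delta$ times the sum of $\nu$ over $v$ and its children.

\medskip
\noindent\emph{Domination.} Let $d$ be the distance in $\cT$, and put
$$M_v=\sup_{\tilde v\in\cT}4^{-d(v,\tilde v)}\,\nu_{\tilde v}.$$
This is finite by \eqref{e.growth}, and $M_{\tilde v}\leq4^{d(v,\tilde v)}M_v$. The bounds on \eqref{e.local} give an absolute constant $C_1$ such that, for every $v$ and every neighbour $\tilde v$ of $v$,
\begin{equation}\label{e.cone}
\nu_v-|a_v|\leq C_1\delta M_v,\qquad|a_{\tilde v}-a_v|\leq C_1\delta M_v .
\end{equation}
Now let $\tilde v$ be at any distance $d$ from $v$. Adding these inequalities along the path from $v$ to $\tilde v$ gives
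$$\nu_{\tilde v}\leq|a_v|+C_1\delta M_v(1+4+\cdots+4^d)\leq|a_v|+2C_1\delta\,4^dM_v .$$
Hence $M_v\leq|a_v|+2C_1\delta M_v$, and so $M_v\leq2|a_v|$. Returning to \eqref{e.cone}, we get
$$a_{v'}=a_v(1+O(\delta)),\qquad \sigma_v=a_v\big(e_{f(v)+1}+O(\delta)\big)\quad(v\neq o).$$
Since $a_o=1$, no $a_v$ vanishes.

Assertion 2) now follows from \eqref{e.normalized}. Together with \eqref{e.model} and the above formulas for $h_o$, it shows that $h_v=a_v(1+O(\delta))$ on $\partial D_j$. The maximum principle gives 1).
\end{demo}

\begin{lemm}\label{l.disjoint}
If $\alpha\neq\alpha'$, then $S_j(\alpha)\cap S_j(\alpha')=\emptyset$ and $N_j(\alpha)\cap N_j(\alpha')=\emptyset$ for $j=1,2,3$.
\end{lemm}

\begin{demo}
Up to exchanging them, $\alpha$ and $\alpha'$ have the form considered in Proposition \ref{p.disjoint}, with $u$ their longest common prefix. The sheets are disjoint because $\Pi_v$ does not vanish on $D_j$. If $v=o$, the two necks lie in different boxes. Otherwise they lie in the same box, and Lemma \ref{l.winding} applies.
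\end{demo}

\section{The lamination}

\subsection{Proof of the main theorem}

Let $\cL$ be the union of all the sheets $S_j(\alpha)$ and all the necks $N_j(\alpha)$.

\begin{demo}[Proof of Theorem \ref{t.main}]
\emph{$\cL$ is a lamination.} The pieces are compact and depend continuously on $\alpha\in K$, so $\cL$ is compact. By Lemmas \ref{l.regions} and \ref{l.disjoint}, two different pieces can only meet if one is a sheet and the other is a neck, at a boundary point of the sheet. Such a point lies on the neck to which the sheet is glued, and hence on no other neck. So the pieces meet only along the circles described after \eqref{e.chain}, and there they continue each other holomorphically.

It follows that near each of its points $\cL$ is a union of pairwise disjoint holomorphic graphs over a disc in one of the coordinates $x_j$, $z$, $w$. These graphs depend continuously on a parameter in an open and closed subset of $K$. Thus $\cL$ is a lamination with Cantor transversals.

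\medskip
\noindent\emph{Holonomy.} The points of the sheets $S_3(\alpha)$ over $x=1/2$ form a transversal which meets every leaf. We identify it with $K$. Following \eqref{e.chain}, we see that $\alpha\mapsto0\alpha$ and $\alpha\mapsto1\alpha$ are holonomy maps defined on all of $K$. The leaf through $\alpha$ contains $u\alpha$ for every finite word $u$, so it is dense. In particular no leaf is compact.

The images of the two holonomy maps form a partition of $K$. A transverse invariant measure $\tau$ would therefore satisfy $\tau(K)=2\tau(K)$, so it would vanish. This proves 1).

\medskip
\noindent\emph{Topology of the leaves.} The leaves correspond to the components of the trivalent graph on $K$ in which $\alpha$ is joined to $0\alpha$ and $1\alpha$. Vertices correspond to pairs of pants and edges to annuli. A component is a tree unless it contains a periodic sequence. This proves 3).

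\medskip
\noindent\emph{The Lipschitz property.} Fix $\alpha\neq\alpha'$ and use the notation of Proposition \ref{p.disjoint}. Since $\Pi_v$ has degree at most $18$, the ratio $\max|\Pi_v|/\min|\Pi_v|$ on $D_j$ is bounded in terms of $\delta$ alone. This gives the Lipschitz condition on the sheets.

For two necks in the same box, consider the function $\Theta$ of Lemma \ref{l.winding}. Its modulus is comparable to $|m_va_v|$ on both boundary circles. As $\Theta$ has no zero, the same is true on the whole neck, by the maximum principle applied to $\Theta$ and $1/\Theta$. Where $|z|>2/5$, both necks are graphs with $|w|<25/32$, and formula \eqref{e.Theta} holds for these graphs with $\theta=O(\delta)$. So their difference is comparable to $|m_va_v|$. The same holds where $|w|>2/5$. The estimates for sheets and necks are both valid on the gluing circles, so they combine in the charts which cross these circles.

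\medskip
\noindent\emph{Dimension.} Give $K$ the metric in which two sequences whose longest common prefix has length $k$ are at distance $\delta^k$. Its Hausdorff dimension is $\log2/\log(1/\delta)$. By \eqref{e.ansatz} and Lemma \ref{l.sizes}, the maps $g_j$ are Lipschitz for this metric. Hence so are the families of graphs in the charts of $\cL$, and
$$\dim\cL\leq2+\frac{\log2}{\log(1/\delta)}.$$
Taking $\delta$ small completes the proof of 2).
\end{demo}

\subsection{Absence of a tangent holomorphic foliation}

\begin{prop}\label{p.nofoliation}
No singular holomorphic foliation of $\PP^2$ is tangent to $\cL$.
\end{prop}

\begin{demo}
Suppose that there is one. Its singular set is finite, so we can choose $r\in(1/2,1)$ such that no sheet $S_2(\alpha)$ contains a singular point over the circle $|x_2|=r$. Near the part of the sheets lying over this circle, the foliation is given by an equation $dy_2/dx_2=Q(x_2,y_2)$ with $Q$ holomorphic.

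The logarithmic derivative of $F_{2,\alpha}-F_{2,\alpha'}$ is then a divided difference of $Q$. So, as $\alpha'\to\alpha$, the winding number of $F_{2,\alpha}-F_{2,\alpha'}$ on the circle converges uniformly to the continuous function
$$\alpha\longmapsto\frac1{2\pi i}\int_{|x_2|=r}\frac{\partial Q}{\partial y_2}\big(x_2,\delta F_{2,\alpha}(x_2)\big)\,dx_2 .$$
By Proposition \ref{p.disjoint} this winding number is $n(2,u)$, where $u$ is the longest common prefix of $\alpha$ and $\alpha'$. Thus, for long words $u$, the integer $n(2,u)$ depends only on a bounded number of initial letters of $u$. In particular
$$\Sigma_k=\sum_{\ell(u)=k}n(2,u)$$
is even for large $k$. But the rules of Section 3.2 give $\Sigma_0=4$ and $\Sigma_{k+1}=\Sigma_k+15\cdot2^k$. So $\Sigma_k=15\cdot2^k-11$, which is odd for $k\geq1$.
\end{demo}

\section{Projective surfaces and u-Gibbs states}

\subsection{Lifting to branched coverings}

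\begin{demo}[Proof of Theorem \ref{t.surfaces}]
Let $X$ be a smooth projective surface. A generic linear projection gives a finite map $\pi:X\to\PP^2$. Let $\Gamma\subset\PP^2$ be its branch curve, and let $\cL$ be our lamination, with $\log2/\log(1/\delta)<1$.

We first move $\cL$ so that it avoids the singular points of $\Gamma$ and its leaves are transverse to $\Gamma$. The group $PGL(3,\CC)$, of real dimension $16$, acts transitively on the space $Z$ of tangent directions of $\PP^2$, of real dimension $6$. Let $\hat\cL\subset Z$ be the set of directions tangent to the leaves. By Cauchy's estimates, the dimension bound of Section 5.1 also applies to $\hat\cL$, so $\dim\hat\cL<3$. Let $\hat\Gamma\subset Z$ be the complex curve formed by the tangent directions at smooth points of $\Gamma$ and all the directions at its singular points.

The pairs $(A,p)$ with $p\in\hat\cL$ and $Ap\in\hat\Gamma$ form a bundle over $\hat\cL\times\hat\Gamma$ with fibers of dimension $10$. This set has Hausdorff dimension less than $3+2+10<16$. Hence $A\hat\cL\cap\hat\Gamma=\emptyset$ for some $A\in PGL(3,\CC)$, and we replace $\cL$ by $A\cL$.

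Over a smooth point of $\Gamma$, each germ of $\pi$ is $(x,y)\mapsto(x^e,y)$ in suitable coordinates, with $\Gamma=\{x=0\}$. By transversality, the plaques of $\cL$ near such a point are graphs $y=F_\alpha(x)$. Their preimages are the disjoint graphs $y=F_\alpha(x^e)$. Elsewhere over $\cL$, the map $\pi$ is a local biholomorphism. So $\pi^{-1}(\cL)$ is a Lipschitz lamination.

Suppose that it has a transverse invariant measure. Summing over preimages defines a non-zero measure on the transversals of $\cL$ which miss $\Gamma$. This measure is invariant under holonomy along paths missing $\Gamma$. Every path in a leaf is homotopic to such a path, since $\Gamma$ meets the leaf in a discrete set. This contradicts Theorem \ref{t.main}. Any minimal closed union of leaves of $\pi^{-1}(\cL)$ therefore has the required properties.
\end{demo}

\subsection{The laminated geodesic flow}

We use four known results.
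\begin{itemize}
\item[$\cdot$] On a compact Riemann surface lamination without transverse invariant measure, all the leaves are hyperbolic. Their Poincar\'e metrics, with all their leafwise derivatives, vary continuously \cite{Candel}.
\item[$\cdot$] A bi-Lipschitz lamination in a compact K\"ahler surface which directs no positive closed current directs a unique positive $dd^c$-closed current of mass one \cite[Theorem 1.1]{DNS}.
\item[$\cdot$] On a compact lamination by hyperbolic surfaces, projection from the unit tangent bundle is a bijection from u-Gibbs states to harmonic measures; see \cite{BM} and \cite[Section 4.2]{BGM}.
\item[$\cdot$] For Lebesgue almost every point of every center-unstable leaf, all the accumulation points of the empirical measures along its positive orbit are u-Gibbs states \cite[Theorem 1]{BGM}.
\end{itemize}

\begin{demo}[Proof of Corollary \ref{c.flow}]
Our laminations have no transverse invariant measure, so the first result applies. Directed positive closed currents are the same thing as transverse invariant measures, so the second result applies too. Multiplying by the Poincar\'e area form identifies directed positive $dd^c$-closed currents with harmonic measures. Hence there is a unique harmonic probability measure and, by the third result, a unique u-Gibbs state $\mu$.

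By the fourth result, the empirical measures converge to $\mu$ almost everywhere in every center-unstable leaf. Since the curvature is constant, these leaves form a smooth foliation of the unit tangent bundle of each leaf of the lamination. Fubini's theorem concludes the proof.
\end{demo}

\end{document}
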